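\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{propo}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Omb}{\overline{\Omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{\bf Reachable states of incompressible Euler fluids with an uncontrolled wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
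We study the boundary controllability of the 2D and 3D incompressible Euler equations when
the controls miss some components of the boundary. Kelvin's theorem then confines the state
to the class of fields that are isovortical to the initial one near the uncontrolled wall.
We prove that the states reachable at any given positive time are $C^\infty$-dense in this
class. This identifies the closure of the reachable set in all the spaces $W^{k,p}$; the
results of J.-M.~Coron and O.~Glass on this question are two-dimensional and stop at $k=2$.
We also prove that the whole class can be reached exactly if and only if, near the wall, the
initial vorticity is locally constant (in 2D) or zero (in 3D).
\end{abstract}

\noindent\textbf{Mathematics Subject Classification:} 93B05, 93B03, 35Q31, 76B75, 17B66

\section{Introduction}

Throughout the paper, $\Om$ is a bounded connected open subset of $\R^N$, $N=2$ or $3$, with
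$C^\infty$ boundary $\Gamma$ and outward unit normal $n$. The controls act on a nonempty open
set $\Gamma_0\subset\Gamma$. The \emph{wall} $S$ is the union of the components of $\Gamma$
that do not meet $\Gamma_0$, and we assume that $S\neq\emptyset$. A typical example is a tank
that contains an obstacle and is controlled from its outer boundary. We put
\[
r(x):=\operatorname{dist}(x,S),\qquad \cC_\rho:=\{x\in\Omb: r(x)<\rho\}.
\]
The words ``near $S$'' mean ``in some collar $\cC_\rho$''.

The velocity $y$ and the pressure $\mathsf p$ of the fluid obey
\begin{equation}\label{euler}
\left\{\begin{array}{ll}
y_t+(y\cdot\nabla)y=-\nabla\mathsf p,\quad \dv y=0&\text{in }\Om\times(0,T),\\
y\cdot n=0&\text{on }(\Gamma\setminus\Gamma_0)\times(0,T).
\end{array}\right.
\end{equation}
As is customary, the controls are not displayed. They are the normal velocity on $\Gamma_0$
and the inflow data, and they are read off from the solution. We use the following terms.
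\begin{itemize}
\item The space of \emph{states} is
$\bV:=\{y\in C^\infty(\Omb;\R^N):\dv y=0,\ y\cdot n=0\text{ on }\Gamma\setminus\Gamma_0\}$,
with the $C^\infty$ topology.
\item A \emph{trajectory} is a field $y\in C^0([0,T];C^{1,\alpha}(\Omb))$, for some
$\alpha\in(0,1)$, that solves \eqref{euler} for some distribution $\mathsf p$.
It is \emph{regular} if $y\in C^0([0,T];\bV)$.
\item $R_T(y_0)$ is the set of the final states $y(T)$ of the regular trajectories with
$y(0)=y_0$.
\end{itemize}

When $S$ is empty, \eqref{euler} is exactly controllable at any time. This is due to
Coron~\cite{C93,C96} for $N=2$ and to Glass~\cite{G00} for $N=3$, and it rests on the return
method~\cite{C92}. When $S$ is not empty it is false, because the particles on $S$ never
leave $S$ and Kelvin's theorem applies to them. One is led to the following problem:
\begin{quote}\it
Which states can be reached, approximately or exactly, in the presence of a wall?
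Is Kelvin's theorem the only obstruction?
\end{quote}
For $N=2$ and $p<\infty$, Coron~\cite{C96} proved approximate controllability in $L^p$.
Glass~\cite{G01} obtained it in $W^{1,p}$ when the circulations around the components of $S$
agree, and in $W^{2,p}$ under a further hypothesis on the two vorticities on $S$.
We know of no description of the reachable states in stronger norms, or in dimension three.

Let us state the obstruction precisely. A \emph{wall motion} is the time-one map $\Phi$ of a
field $V\in C^0([0,1];C^\infty(\R^N;\R^N))$ that is supported in a fixed compact set, tangent
to $S$ and divergence-free in a fixed collar. It acts on velocities as on one-forms:
$\Phi_*y:=(D\Phi^{-1})^{T}\,y\circ\Phi^{-1}$. The \emph{Kelvin class} of $y_0\in\bV$ is
\[
K(y_0):=\{y_1\in\bV:\ y_1-\Phi_*y_0\text{ is a gradient near }S\text{ for some wall motion }\Phi\}.
\]
Gradients are always those of single-valued functions, so the condition says that $\Phi$
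carries the circulations of $y_0$ near $S$ to those of $y_1$. Wall motions form a group, hence
the Kelvin classes form a partition of $\bV$. Their definition involves neither the dynamics
nor the position of $\Gamma_0$ in $\Gamma\setminus S$, except through $\bV$.

\begin{thm}\label{T1}
For every $y_0\in\bV$ and every $T>0$, the set $R_T(y_0)$ is contained in $K(y_0)$ and is
dense in $K(y_0)$ for the topology of $C^\infty(\Omb)$.
\end{thm}

In a norm of finite order, only finitely many derivatives on $S$ matter. For $k\ge1$, let
$K_k(y_0)$ be the set of the $y_1\in\bV$ such that, for some wall motion $\Phi$, the field
$w=y_1-\Phi_*y_0$ has zero circulation along every closed curve of $S$ and satisfies
$\curl w=O(r^{k-1})$. Let $K_0(y_0):=\bV$.

\begin{cor}\label{C1}
Let $y_0\in\bV$, $T>0$, $k\ge0$ and $1\le p<\infty$. Then $R_T(y_0)$ is a dense subset of
$K_k(y_0)$ for the norm of $W^{k,p}(\Om)$.
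\end{cor}

For $N=2$ and $k=0,1,2$ we recover the results quoted above. The higher conditions are not
redundant. For instance, if $N=2$, $\omega=\curl y$ and $\tau$ is arc length on $S$, wall
motions preserve the value of $(\partial_n\omega)^2\,\partial_\tau^2\omega$ at the critical
points of $\omega|_S$.

The proof of Theorem~\ref{T1} has three ingredients.
\begin{itemize}
\item As in \cite{C96,G00}, a fast potential flow takes every particle outside a thin collar
out of $\Om$ and back. Meanwhile, the circulation that it carries can be reset.
\item The collar itself can only be deformed. We show that potential flows driven from
$\Gamma_0$ approximate every wall motion to infinite order along $S$
(Proposition~\ref{P2}). This is the main new point. A potential flow has one free function on
$S$, whereas the Taylor series of a wall motion involves infinitely many. The missing ones
come from Lie brackets and from the curvature of $S$.
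\item The state is repeatedly brought back near $y_0$. This prevents blow-up and allows us to
prescribe $T$.
\end{itemize}
The first two ingredients give the following short-time statement, from which
Theorem~\ref{T1} will be deduced.

\begin{propo}\label{P1}
Let $z_0\in\bV$, $y_1\in K(z_0)$, and let $\cU$ be a neighborhood of $y_1$ in $\bV$. There
are $\eps_0>0$ and a neighborhood $\cU_0$ of $z_0$ in $\bV$ such that
$R_\eps(z)\cap\cU\ne\emptyset$ for all $z\in\cU_0$ and all $\eps\in(0,\eps_0]$.
\end{propo}

\begin{rmq}
Curvature is essential: Theorem~\ref{T1} fails in the channel $(\R/\mathbb Z)\times(0,1)$ with
$S=\{x_2=0\}$. Let $\curl y_0=x_2$ near $S$. Along a regular trajectory $y=(y^1,y^2)$, the
vorticity $\omega$ vanishes on $S$, and so do $\partial_2y^1$ and $\partial_2^2y^2$. Hence
$b=\partial_2^2\omega|_S$ solves $b_t+y^1\partial_1b+2(\partial_2y^2)b=0$, and $b\equiv0$.
But the flow of $(x_2a(x_1),-x_2^2a'(x_1)/2)$ produces elements of $K(y_0)$ with $b=a'$.
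\end{rmq}

We turn to exact controllability. Let us say that $y_0$ is \emph{trivial at the wall} if,
near $S$, $\curl y_0$ is locally constant ($N=2$) or zero ($N=3$). This property turns out to
be necessary and sufficient.

\begin{thm}\label{T2}
Let $y_0\in\bV$.
\begin{itemize}
\item[(a)] If $y_0$ is trivial at the wall, then for all $y_1\in K(y_0)$, $T>0$ and $k\ge2$
there is a trajectory $y\in C^0([0,T];C^k(\Omb))$ with $y(0)=y_0$ and $y(T)=y_1$.
\item[(b)] Otherwise, there is a dense subset of $K(y_0)$ none of whose elements is reached
from $y_0$ by any trajectory, at any time.
\end{itemize}
\end{thm}

Part (a) comes from a fixed-point argument in which the correction depends on the unknown
final position of the particles. Part (b) holds because the particles close to $S$ carry
bounds on all the derivatives of the velocity, which a small isovortical perturbation can
violate. In case (b) we do not describe the reachable set itself, only its closure. In case
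(a) we do not know whether the trajectory can always be chosen regular.

Some of the tools have been used elsewhere. Harmonic approximation serves to move sets of
particles in~\cite{GH}. For Lie brackets on groups of diffeomorphisms, see
\cite{AS,AK}. That gradient fields generate all vector fields is proved in~\cite{KMP}.
Brackets of harmonic gradients and transported one-forms also appear in the recent
work~\cite{HLZ} on the no-slip Navier--Stokes equations, where the transport takes place
away from the wall.

Section~\ref{S2} collects the preliminary material. Theorem~\ref{T1} and Corollary~\ref{C1}
are deduced from Proposition~\ref{P1} in Section~\ref{S3}, and that proposition is proved in
Sections~\ref{S4} and~\ref{S5}. Section~\ref{S6} contains the proof of Theorem~\ref{T2}.

\section{Preliminary results}\label{S2}

We fix $r_0>0$ such that the closed two-sided neighborhood of $S$ of width $r_0$ is tubular
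and does not meet $\Gamma\setminus S$. The letter $s$ denotes an integer $\ge3$, and $e^{tV}$
is the flow of an autonomous field $V$.

Let $P$ be the $L^2(\Om)$-orthogonal projector onto the divergence-free fields tangent to
$\Gamma$. Then $Q:=I-P$ is the projector onto gradients. Both are bounded in $W^{k,p}(\Om)$
for $1<p<\infty$, and both map $\bV$ into itself. For a one-form $m$ on $\R^N$, put
$|m|_s:=\|m\|_{H^{s-1}}+\|dm\|_{H^{s-1}}$. The regularity theory of the div-curl system
\cite{BB,FT} gives
\begin{equation}\label{divcurl}
\|P(m|_\Om)\|_{H^s(\Om)}\le C_s|m|_s .
\end{equation}
We write $Pm$ for $P(m|_\Om)$.

We fix a linear extension operator $E$, bounded from $H^k(\Om)$ to $H^k(\R^N)$ for all
$k\geq0$, whose values are supported in a fixed ball. When $N=2$, we require in addition that
\begin{equation}\label{Ediv}
\dv Ey=0\ \text{ in }\R^2\quad\text{if $\dv y=0$ and $y$ has zero flux through each
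component of $\Gamma$.}
\end{equation}
To achieve this, start from any extension operator $E_0$ as above. Let $\nabla^\perp\psi$,
with $\int_\Om\psi=0$, be the orthogonal projection of $y$ on $\nabla^\perp H^1(\Om)$, and set
$Ey:=\nabla^\perp E_0\psi+E_0(y-\nabla^\perp\psi)$.

Let $L_vm=(v\cdot\nabla)m+(Dv)^Tm$ be the Lie derivative of one-forms. We have
\[
L_yy=(y\cdot\nabla)y+\tfrac12\nabla|y|^2,\qquad L_y\nabla q=\nabla(y\cdot\nabla q).
\]
This yields Weber's form of the Euler equations (see e.g.~\cite{Con}):
\begin{equation}\label{weber}
\text{if $y-m$ is a gradient and $m_t+L_ym=0$ in $\Om$, then $y_t+(y\cdot\nabla)y$ is a gradient.}
\end{equation}
Conversely, let $y$ be a regular trajectory and put $m:=y_0-\int_0^t(y\cdot\nabla)y$. Then
$y-m$ and $m_t+L_ym$ are gradients. Integration along the flow of $Ey$ gives Kelvin's theorem:
\begin{equation}\label{kelvin}
R_T(y_0)\subset K(y_0).
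\end{equation}
Trajectories can be concatenated. If $y$ is a trajectory, so are $-y(T-t)$ and
$\eps^{-1}y(t/\eps)$.

\subsection{Construction of the reference trajectories}

Let $\cH$ be the space of the harmonic functions $\varphi\in C^\infty(\Omb)$ such that
$\partial_n\varphi$ vanishes outside $\Gamma_0$ and has zero mean on each component of
$\Gamma$. Let $\cG$ be the group of diffeomorphisms of $\R^N$ generated by the maps
$e^{E\nabla\varphi}$, $\varphi\in\cH$. The next two lemmas are variants of arguments
in \cite{C96,G00}.

\begin{lemma}\label{Lrunge}
Let $\Gamma_1\subset\Gamma_0$ be a nonempty open subset of one component of $\Gamma$, and let
$\varphi$ range over the elements of $\cH$ with $\supp\partial_n\varphi\subset\Gamma_1$. Then
the traces $\varphi|_S$ are dense in $C^\infty(S)$. Moreover, the vectors $\nabla\varphi(x)$
fill $T_x\Gamma$ if $x\in\Gamma\setminus\overline\Gamma_1$, and they fill $\R^N$ if $x\in\Om$.
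\end{lemma}

\begin{proof}
Let $\mu$ be a distribution on $\Gamma$, supported away from $\overline\Gamma_1$, that
annihilates all these $\varphi$. Then $\langle\mu,1\rangle=0$, so there is a harmonic function
$z$ with $\partial_nz=\mu$, smooth up to $\Gamma\setminus\supp\mu$; see~\cite{LM}. Green's
formula gives $\int_{\Gamma_1}z\,\partial_n\varphi=0$. Here $\partial_n\varphi$ is an arbitrary
element of $C_c^\infty(\Gamma_1)$ with zero mean. Thus $z$ is constant on $\Gamma_1$, where
also $\partial_nz=0$. By unique continuation $z$ is constant, and $\mu=0$. Taking $\mu$
supported in $S$, or a tangential derivative of $\delta_x$, we get the first two assertions.

If $x\in\Om$ and $\xi\cdot\nabla\varphi(x)=0$ for all $\varphi$, solve
$\Delta z=\xi\cdot\nabla\delta_x$, $\partial_nz=0$. The same argument shows that $z$ is
constant in $\Om\setminus\{x\}$, which forces $\xi=0$.
\end{proof}

\begin{lemma}\label{Lexit}
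For each $x\in\Omb\setminus S$ there is $\Psi\in\cG$ such that $\Psi(x)\notin\Omb$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lrunge} and the inverse function theorem, the orbits of $\cG$ meet $\Om$ in open
sets. Hence $\Om$ lies in one orbit. Given $x\in\Gamma$, choose $\Gamma_1$ with
$x\notin\overline\Gamma_1$. The corresponding fields are tangent to $\Gamma$ near $x$ and span
$T_x\Gamma$. So the orbits meet $\Gamma$ in relatively open sets, and each component of
$\Gamma$ lies in one orbit. Finally, for $x\in\Gamma_0$ there is $\varphi\in\cH$ with
$\partial_n\varphi(x)>0$. The curve $t\mapsto e^{tE\nabla\varphi}(x)$ passes from $\Om$ to
$\R^N\setminus\Omb$ at $t=0$. Therefore $\Omb\setminus S$ lies in a single orbit, which is not
contained in $\Omb$.
\end{proof}

A \emph{scheme} consists of the following objects:
\begin{itemize}
\item a finite sum $\bar y=\sum_l\theta_l(t)\nabla\varphi_l$, with
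$\theta_l\in C_c^\infty(0,1)$ and $\varphi_l\in\cH$; we denote by $\bar Y_t$ the flow of
$E\bar y$;
\item compact sets $A_1,\dots,A_I\subset\R^N$ and functions $\beta_i\in C^\infty([0,1])$, with
$\beta_i(0)=0$ and $\beta_i(1)=1$, such that $\bar Y_t(A_i)\cap\Omb=\emptyset$ for
$t\in\supp\beta_i'$.
\end{itemize}
The \emph{trivial scheme} is the one with $\bar y=0$ and $I=0$.

\begin{lemma}\label{Lscheme}
Let $\Psi\in\cG$ and $\rho\in(0,r_0)$. There are a scheme with $\bar Y_1=\Psi$ and functions
$\psi_i\in C_c^\infty(\R^N)$, supported in $\Psi(A_i)$, such that $\sum_i\psi_i=1$ in a
neighborhood of $\Omb\setminus\cC_\rho$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lexit} and compactness, $\Omb\setminus\cC_\rho$ is covered by open balls
$B_1,\dots,B_I$ such that $\Psi_i(\overline B_i)\cap\Omb=\emptyset$ for some $\Psi_i\in\cG$.
Let $(\psi_i)$ be a subordinate partition of unity and $A_i:=\Psi^{-1}(\overline B_i)$. Use
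functions $\theta_l$ of integral one, with successive disjoint supports, to make $\bar Y_t$
pass through
\[
\mathrm{Id},\quad \Psi,\quad \Psi_1\circ\Psi,\quad \Psi,\quad \dots,\quad
\Psi_I\circ\Psi,\quad \Psi,
\]
with a pause at each stage. Let $\beta_i$ increase from $0$ to $1$ during the pause at
$\Psi_i\circ\Psi$.
\end{proof}

\subsection{Perturbation of a reference trajectory}

Fix a scheme. Let $\mathcal B_\nu$ be the set of the $v\in C^0([0,1];L^2(\Om))$ with
$\|v(t)\|_{H^3}\le\nu$ for all $t$. For $v\in\mathcal B_\nu$, let $Y_t^v$ be the flow of
$E(\bar y+v)$. Given one-forms $m_0,\dots,m_I$ on $\R^N$, with $\supp m_i\subset A_i$ for
$i\ge1$, put
\[
m^v(t):=(Y^v_t)_*\Big(m_0+\sum_{i=1}^I\beta_i(t)m_i\Big),\qquad D_s:=\sum_{i=0}^I|m_i|_s .
\]

\begin{lemma}\label{Ltransport}
There are $\nu\in(0,1]$ and constants $C_s$, depending only on the scheme, such that the
following holds when $v\in\mathcal B_\nu$ and $D_3<\infty$. One has
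$m^v_t+L_{\bar y+v}m^v=0$ in $\Om\times(0,1)$, and
\begin{equation}\label{tame}
\|Pm^v(t)\|_{H^s}\le C_s\Big(D_s+D_3\int_0^t\|v\|_{H^s}\Big),\qquad
\|\partial_tPm^v(t)\|_{L^2}\le C_3D_3 .
\end{equation}
Moreover, as long as $D_3$ stays bounded, $Pm^v\in C^0([0,1];L^2)$ depends continuously on
$v\in C^0([0,1];L^2)$ and on the $m_i\in L^2$.
\end{lemma}

\begin{proof}
We have $m^v_t+L_{E(\bar y+v)}m^v=\sum_i\beta_i'\,(Y_t^v)_*m_i$. If $\nu$ is small, then
$Y^v_t(A_i)\cap\Omb=\emptyset$ for $t\in\supp\beta_i'$, and the right-hand side vanishes in
$\Om$.

A form $f$ transported by a field $u$ satisfies the classical estimates
(see e.g.~\cite{MB} for the calculus inequalities)
\[
\|f(t)\|_\infty\le\|f(0)\|_\infty\, e^{C\int_0^t\|\nabla u\|_\infty},\qquad
\frac{d}{dt}\|f\|_{H^{s-1}}\le C_s\big(\|\nabla u\|_\infty\|f\|_{H^{s-1}}
+\|u\|_{H^s}\|f\|_\infty\big).
\]
Apply them to $(Y^v_t)_*m_i$ and to its exterior derivative, which is also transported. Since
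$H^2\subset L^\infty$, Gronwall's lemma gives
\begin{equation}\label{push}
|(Y_t^v)_*m_i|_s\le C_s\Big(|m_i|_s+|m_i|_3\int_0^t\|v\|_{H^s}\Big).
\end{equation}
Together with \eqref{divcurl} and the equation for $m^v$, this proves \eqref{tame}.

By interpolation, convergence in $C^0([0,1];L^2)$ within $\mathcal B_\nu$ implies convergence
in $C^0([0,1];C^1)$. The flows and their inverses then converge in the same sense. Likewise
the $m_i$ converge uniformly, and the last assertion follows.
\end{proof}

\begin{lemma}\label{Lsolve}
There are $\delta>0$ and constants $C_s$, depending only on the scheme, with the following
property. Let the $m_i$ be smooth and compactly supported, let $h_0,h_1\in Q\bV$, and put
$D_s':=D_s+\|h_0\|_{H^s}+\|h_1\|_{H^s}$. If $D_3'\le\delta$, there is $v\in\mathcal B_\nu$
such that
\begin{equation}\label{fixed}
v=Pm^v+(1-t)h_0+th_1,\qquad \|v(t)\|_{H^s}\le C_sD_s'\quad\text{for all $s$ and $t$}.
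\end{equation}
The field $\bar y+v$ is a regular trajectory on $[0,1]$.
\end{lemma}

\begin{proof}
Let $F(v)$ be the right-hand side of the equation in \eqref{fixed}. If $\delta\le1$, then
\eqref{tame} gives $\|F(v)(t)\|_{H^s}\le c_s(D_s'+\int_0^t\|v\|_{H^s})$ for some constants
$c_s$. The set
\[
\{v\in C^0([0,1];L^2):\ \|v(t)\|_{H^s}\le c_sD'_se^{c_st}\ \text{ for all $s$ and $t$}\}
\]
is closed and convex. It lies in $\mathcal B_\nu$ if $c_3\delta e^{c_3}\le\nu$, and then $F$
maps it continuously into itself. The image is relatively compact, by \eqref{tame} and
Ascoli's theorem. Schauder's theorem provides a fixed point $v$. By interpolation,
$v\in C^0([0,1];\bV)$. Since $\bar y+v-m^v$ is a gradient, \eqref{weber} shows that $\bar y+v$
is a trajectory.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S3}

In this section we take Proposition~\ref{P1} for granted. The inclusion
$R_T(y_0)\subset K(y_0)$ is \eqref{kelvin}.

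We first show that regular trajectories starting from $y_0$ exist on arbitrarily long
intervals. Apply Proposition~\ref{P1} with $z_0=y_1=y_0$ and $\cU=\bV$. We get $\eps_*>0$ and a
neighborhood $\cU_*$ of $y_0$, each point of which is the initial state of a regular
trajectory of duration $\eps_*$. Let $z$ be the final state of any regular trajectory starting
from $y_0$. By \eqref{kelvin}, $y_0\in K(z)$. Hence Proposition~\ref{P1} allows us to continue
this trajectory until it enters $\cU_*$, and then for a further time $\eps_*$. This can be
repeated indefinitely.

Now let $y$ be a regular trajectory on $[0,T]$ with $y(0)=y_0$. Let $y_1\in K(y_0)$ and let
$\cU$ be a neighborhood of $y_1$. Apply Proposition~\ref{P1} with $z_0=y(T)$. For small $\eps$
we have $y(T-\eps)\in\cU_0$. So the restriction of $y$ to $[0,T-\eps]$ can be continued to a
regular trajectory on $[0,T]$ that ends in $\cU$. This proves Theorem~\ref{T1}.\qed

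\begin{proof}[Proof of Corollary~\ref{C1}]
Since $K(y_0)\subset K_k(y_0)$, it suffices to show that $K(y_0)$ is dense in $K_k(y_0)$. We
may assume that $p>1$. Let $y_1\in K_k(y_0)$ and $w=y_1-\Phi_*y_0$, with $\Phi=\mathrm{Id}$ if
$k=0$.

We claim that $w-\nabla q=O(r^k)$ for some smooth $q$. If $k=0$, take $q=0$. If $k\ge1$, the
restriction of the form $w$ to $S$ has a primitive. Extend it to a function $q$ near $S$ by
integrating $w$ along the normals. In normal coordinates, $w-dq$ has no $dr$ component and
vanishes at $r=0$. Its $r$-derivative is $dw(\partial_r,\cdot)=O(r^{k-1})$, which proves the
claim.

Let $\chi\in C_c^\infty([0,r_0))$ be equal to $1$ near $0$, and put
$g_\delta:=\chi(r/\delta)(w-\nabla q)$. Then $\|g_\delta\|_{W^{k,p}}=O(\delta^{1/p})$. The
states $y_1-Pg_\delta$ belong to $K(y_0)$ and tend to $y_1$ in $W^{k,p}$.
\end{proof}

\section{Proof of Proposition~\ref{P1}. The motion near the wall}\label{S4}

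We say that smooth maps $f_j$ converge to $f$ \emph{on $S$} if every partial derivative of
$f_j-f$, including that of order zero, tends to zero uniformly on $S$. This convergence is
defined by a pseudometric. For diffeomorphisms that preserve $S$, it is compatible with
composition and inversion. If $V_j\to V$ on $S$ and these fields are tangent to $S$, then
$e^{V_j}\to e^V$ on $S$. Indeed, the derivatives of the flow at points of $S$ solve ordinary
differential equations that only involve the derivatives of the field on $S$.

\begin{propo}\label{P2}
Every wall motion is the limit on $S$ of a sequence of elements of $\cG$.
\end{propo}

Let $\overline\cG$ be the group of the diffeomorphisms of $\R^N$ that are such limits. Let
$\fX$ be the Lie algebra of the fields in $C_c^\infty(\R^N;\R^N)$ that are tangent to $S$ and
whose divergence vanishes to infinite order on $S$. Put
\[
\fh:=\{V\in\fX:\ e^{tV}\in\overline\cG\ \text{ for all }t\in\R\}.
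\]
This set contains $E\nabla\varphi$ for $\varphi\in\cH$, and it is closed in $\fX$ for the
convergence on $S$. It is a vector space, because $(e^{U/j}\circ e^{V/j})^j\to e^{U+V}$ in
$C^\infty$; see \cite[Chapter~8]{AS}. If $U\in\fh$, it is invariant under
$\Ad_{e^U}$, the push-forward of vector fields by $e^U$. Differentiating
$t\mapsto\Ad_{e^{tU}}V$ at $t=0$, we see that $\fh$ is a Lie algebra.

A wall motion is a $C^\infty$ limit of products of maps $e^V$ with $V\in\fX$, obtained by
freezing the time-dependent field on short intervals. It therefore suffices to prove that
$\fh=\fX$.

\medskip\noindent\textbf{Taylor coefficients.}
Let $W=dn$ be the shape operator of $S$. Write the points close to $S$ as
$\sigma-rn(\sigma)$, with $\sigma\in S$ and $r$ the signed distance. The metric on the level
sets of $r$ is $(I-rW)^2$. We replace $r$ by
\[
\eta:=\int_0^r\det(I-r'W(\sigma))\,dr'=r+O(r^2),
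\]
so that the volume element becomes $d\sigma\,d\eta$. In the coordinates $(\sigma,\eta)$, the
Taylor series of a field $V\in\fX$ is
\[
\sum_{j\ge0}\Big(\eta^ja_j-\frac{\eta^{j+1}}{j+1}(\dv a_j)\,\partial_\eta\Big),\qquad
a_j=a_j(V)\in\Vect(S).
\]
Here $\Vect(S)$ is the space of smooth tangent fields on $S$, and $\dv$ is the surface
divergence. Convergence on $S$ amounts to the convergence of each $a_j$ in $C^\infty(S)$. Every
sequence $(a_j)$ occurs: choose the tangential part by Borel's lemma, integrate in $\eta$ to
get the normal part, and cut off. A direct computation gives
\begin{equation}\label{bracket}
a_l([U,V])=\sum_{i+j=l}\{a_i(U),a_j(V)\}_{ij},\quad
\{a,b\}_{ij}:=[a,b]-\frac{j}{i+1}(\dv a)\,b+\frac{i}{j+1}(\dv b)\,a .
\end{equation}

Let $\varphi\in\cH$ and $f=\varphi|_S$. Since $\Delta\varphi=0$ and $\partial_n\varphi=0$ on
$S$, all the Taylor coefficients of $\varphi$ on $S$ are fixed differential operators applied
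to $f$. Also $\varphi=f+O(r^2)$, so the tangential part of $\nabla\varphi$ is
$(I-rW)^{-2}\nabla_Sf+O(r^2)$. By Lemma~\ref{Lrunge} and the closedness of $\fh$, for
\emph{every} $f\in C^\infty(S)$ there is $G_f\in\fh$ with
\begin{equation}\label{Gf}
a_0(G_f)=\nabla_Sf,\qquad a_1(G_f)=2W\nabla_Sf .
\end{equation}

We introduce the vector spaces
\[
I_j:=\{a_j(V):\ V\in\fh,\ a_0(V)=\dots=a_{j-1}(V)=0\}.
\]
By \eqref{bracket}, $\{I_i,I_j\}_{ij}\subset I_{i+j}$. We are going to show that
$I_j=\Vect(S)$ for all $j$. It will follow that any finite number of coefficients of a field
$V\in\fX$ can be matched by an element of $\fh$. Since $\fh$ is closed, this gives $\fh=\fX$.

\medskip\noindent\textbf{Step 1: $I_0=\Vect(S)$.}
The space $I_0$ is a Lie algebra that contains all gradients, so this is the theorem
of~\cite{KMP}. We include a short proof, which borrows their use of sines and cosines. Write
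$\nabla$ for $\nabla_S$. We have $[\nabla f,\nabla(f^2/2)]=|\nabla f|^2\nabla f\in I_0$. By
polarization,
\[
B(f,g):=|\nabla f|^2\nabla g+2(\nabla f\cdot\nabla g)\nabla f\in I_0 .
\]
This expression is linear in $\nabla f\otimes\nabla f$, whence
\[
B(h\cos g,g)+B(h\sin g,g)-B(h,g)=3h^2|\nabla g|^2\nabla g .
\]
Every function is a difference of squares, so $h|\nabla g|^2\nabla g\in I_0$ for all $h$ and
$g$. Local coordinates and a partition of unity give the claim.

\medskip\noindent\textbf{Step 2: if $j\ge1$ and no component of $S$ is a common zero set of
the elements of $I_j$, then $I_j=\Vect(S)$.}
By Step 1, $I_j$ is invariant under the operators $T_ab:=[a,b]-j(\dv a)b$, for all
$a\in\Vect(S)$. We combine them into an operator of order zero, a device familiar from the
representation theory of Lie algebras of vector fields (cf.~\cite{BF}).

Fix $a\in\Vect(S)$ and $h\in C^\infty(S)$, and write $a(h)$ for the derivative of $h$ along
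$a$. Let $Mb:=b(h)\,a+j\,a(h)\,b$. Then
\[
T_{ha}=hT_a-M,\qquad T_{h^2a}=h^2T_a-2hM,\qquad T_a(hb)=hT_ab+a(h)b,
\]
and $M$ commutes with multiplication by functions. Expanding, we find that
\[
T_{h^2a}T_a-2T_{ha}T_{ha}+T_aT_{h^2a}=-2\big(M^2+a(h)M\big).
\]
Moreover,
\[
\big(M^2+a(h)M\big)b=(j+1)\,a(h)\,\big(2b(h)\,a+j\,a(h)\,b\big).
\]
Replacing $a$ by $fa$ multiplies the last expression by $f^2$. Taking differences of squares,
we conclude that
\begin{equation}\label{module}
f\,a(h)\,\big(2b(h)\,a+j\,a(h)\,b\big)\in I_j\qquad
\text{for all } b\in I_j,\ a\in\Vect(S),\ f,h\in C^\infty(S).
\end{equation}

Suppose that $b\in I_j$ does not vanish at $\sigma$, and choose $h$ with $b(h)\ne0$ at
$\sigma$. Taking $a=b$ in \eqref{module}, we get $fb\in I_j$ for all $f$ supported close to
$\sigma$. Then \eqref{module} gives $fa\in I_j$ whenever $a(h)\neq0$ at $\sigma$ and $f$ is
supported close enough to $\sigma$. There is a local frame made of such fields $a$. Hence
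$I_j$ contains all the fields supported in some neighborhood of $\sigma$.

It remains to see that every point of $S$ is of this kind. Let $U\in\fh$, and let $V\in\fh$
satisfy $V=O(\eta^j)$ and $a_j(V)=b$. Then $\Ad_{e^U}V$ belongs to $\fh$ and is $O(\eta^j)$. Its
$j$-th coefficient is a positive function times the push-forward of $b$ by $e^U|_S$. By Step 1,
the maps $e^U|_S$ generate a group that acts transitively on each component of $S$. So the
points where some element of $I_j$ does not vanish form a union of components, that is, all
of $S$. A partition of unity ends this step.

\medskip\noindent\textbf{Step 3: $I_1=\Vect(S)$.}
Each component of $S$ is a compact hypersurface of $\R^N$. It therefore contains a point
$\sigma_0$ where $W$ is definite, for instance a point farthest from the origin. Let $\ell$ be
the geodesic distance to $\sigma_0$. If $\ell_0$ is small, then on $\{0<\ell<\ell_0\}$ the
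unit field $e:=\nabla_S\ell$ is smooth and $\kappa:=We\cdot e$ does not vanish.

For $\alpha\in C_c^\infty(0,\ell_0)$, the field $\alpha(\ell)e$ is the gradient of a smooth
function on $S$. Let $G^\alpha\in\fh$ be the corresponding field in \eqref{Gf}. Choose
$\alpha$ and $\beta$ such that $\gamma:=\alpha\beta'-\alpha'\beta\not\equiv0$, and put
\[
Z:=[G^\alpha,G^\beta]-G^\gamma\in\fh .
\]
Since $[\alpha e,\beta e]=\gamma e$, we have $a_0(Z)=0$. Next,
\[
\{\alpha e,\beta We\}_{01}
=\alpha\beta\big([e,We]-(\dv e)We\big)+(\alpha\beta'-\alpha'\beta)\,We-\alpha'\beta\,\kappa e .
\]
Using \eqref{bracket}, \eqref{Gf} and $\{a,b\}_{10}=-\{b,a\}_{01}$, we obtain
\[
a_1(Z)=2\{\alpha e,\beta We\}_{01}-2\{\beta e,\alpha We\}_{01}-2\gamma We
=2\gamma\,(We+\kappa e).
\]
Thus $a_1(Z)\in I_1$ and $a_1(Z)\cdot e=4\gamma\kappa\not\equiv0$. Step 2 applies.

\medskip\noindent\textbf{Step 4: $I_j=\Vect(S)$ for $j\ge2$.}
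Assume that $I_{j-1}=\Vect(S)$ and let $\sigma\in S$. Choose $a$ and $b$ with $a(\sigma)=0$,
$Da(\sigma)=\mathrm{Id}$ and $b(\sigma)\ne0$. The field $\{a,b\}_{1,j-1}\in I_j$ takes at
$\sigma$ the value
\[
-\Big(1+\frac{(j-1)(N-1)}2\Big)\,b(\sigma)\neq0 .
\]
Step 2 applies again, and Proposition~\ref{P2} is proved.\qed

\section{Proof of Proposition~\ref{P1}. The controlled trajectory}\label{S5}

We may assume that $\cU$ is open. Let $\Phi$ be a wall motion such that $y_1-\Phi_*z_0$ is a
gradient near $S$. Our first aim is to replace $\Phi$ by an element of $\cG$, at the price of
a small change in $y_1$.

Choose $k$ such that $\cU$ contains a ball of $\bV$ centered at $y_1$ for the $H^k$ norm. By
Proposition~\ref{P2}, there are $\Psi_j\in\cG$ such that
\[
w_j:=(\Psi_j)_*Ez_0-\Phi_*Ez_0\to0\quad\text{on }S .
\]
Let $\tau_j$ be the Taylor polynomial of order $k$ of $w_j$ in the variable $r$. With $\chi$ as
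in Section~\ref{S3}, put
\[
g_j:=\chi(r)\,\tau_j+\chi(r/\delta_j)\,(w_j-\tau_j).
\]
The first term tends to zero in $C^k(\Omb)$. For fixed $j$, the second one is $O(\delta_j)$ in
$C^k(\Omb)$. So we can choose the $\delta_j$ in such a way that $g_j\to0$ in $C^k(\Omb)$ and
$g_j=w_j$ near $S$. For large $j$, the state $y_1+Pg_j$ lies in $\cU$, and it differs from
$(\Psi_j)_*z_0$ by a gradient near $S$.

We rename this state $y_1$. There are now $\Psi\in\cG$, $q\in C_c^\infty(\R^N)$ and
$\rho\in(0,r_0)$ such that
\[
w:=Ey_1-\Psi_*Ez_0-\nabla q\quad\text{vanishes in }\cC_\rho .
\]
Take the scheme and the functions $\psi_i$ that Lemma~\ref{Lscheme} associates with $\Psi$ and
$\rho$. For $z\in\bV$ and $\eps>0$, put
\[
m_0=\eps Ez,\qquad m_i=\eps\Psi^*(\psi_iw),\qquad h_0=\eps Qz,\qquad h_1=\eps Qy_1 ,
\]
where $\Psi^*:=(\Psi^{-1})_*$. Then $D'_s\le C_s\eps(1+\|z\|_{H^s})$. If $(z,\eps)$ is close to
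$(z_0,0)$, Lemma~\ref{Lsolve} provides a regular trajectory $y=\bar y+v$. It satisfies
$y(0)=\eps z$ and
\[
\eps^{-1}y(1)=P\Big[(Y_1^v)_*\Big(Ez+\sum_i\Psi^*(\psi_iw)\Big)\Big]+Qy_1 .
\]
After the change of scale, we see that $\eps^{-1}y(1)\in R_\eps(z)$.

Let $(z,\eps)\to(z_0,0)$. By \eqref{fixed}, $v\to0$ in every $H^s$, uniformly in time. Hence
$Y_1^v\to\Psi$ in $C^\infty$. Since $\sum_i\psi_iw=w$ in $\Omb$, it follows that
\[
\eps^{-1}y(1)\to P(\Psi_*Ez_0+w)+Qy_1=P(y_1-\nabla q)+Qy_1=y_1\quad\text{in }C^\infty(\Omb).
\]
Thus $\eps^{-1}y(1)\in\cU$ for all $(z,\eps)$ close enough to $(z_0,0)$. This is
Proposition~\ref{P1}.\qed

\section{Proof of Theorem~\ref{T2}}\label{S6}

\subsection{Data that are trivial at the wall}

We begin with an observation. Suppose that $\curl y_0$ is locally constant ($N=2$) or zero
($N=3$) in $\cC_{2\rho}$, and that $y_1-y_0$ is a gradient there. Let $Y$ be the time-one map
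of a field tangent to $S$. Assume that $Y(\cC_\rho)\subset\cC_{2\rho}$ and, if $N=2$, that $Y$
preserves area in $\cC_\rho$. Then
\begin{equation}\label{obs}
Y^*y_1-y_0\ \text{ is a gradient in }\cC_\rho .
\end{equation}
Indeed, this form is closed in $\cC_\rho$. Its periods can be computed on $S$. They vanish
because the restriction of $y_1$ to $S$ is a closed form and $Y|_S$ is isotopic to the
identity.

In particular, if $y_0$ is trivial at the wall, then $K(y_0)$ consists of the states that
differ from $y_0$ by a gradient near $S$, and they are all trivial at the wall.

We can assume that $y_0$ and $y_1$ are tangent to the whole of $\Gamma$. To see this, apply
Lemma~\ref{Lsolve} with the trivial scheme, $m_0=\eps Ey_0$, $h_0=\eps Qy_0$ and $h_1=0$. After
the change of scale, we get a regular trajectory of arbitrarily short duration from $y_0$ to a
tangent state. Do the same with $-y_1$ and reverse time. By \eqref{kelvin}, the two new states
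belong to $K(y_0)$.

It now suffices to join $y_0$ to $y_1$ in every sufficiently small time $\eps$. The same
result then joins $y_0$ to itself in time $\eps$, and any prescribed duration is obtained by
concatenation.

Fix $s=k+3$, and $\rho<r_0/2$ as in the observation. Take the scheme and the functions
$\psi_i$ given by Lemma~\ref{Lscheme} for $\Psi=\mathrm{Id}$. For $\nu'\le\nu$, consider the
closed convex set
\[
\mathcal E:=\{v\in C^0([0,1];L^2):\ Pv(t)=v(t),\ \|v(t)\|_{H^s}\le\nu'\ \text{ for all }t\}.
\]
Let $v\in\mathcal E$ and $Y:=Y_1^v$. This map preserves $S$ and each of its sides. If $N=2$, it
preserves area by \eqref{Ediv}. If $\nu'$ is small, it is uniformly close to the identity, so
that
\begin{equation}\label{close}
Y(\cC_\rho)\subset\cC_{2\rho},\qquad
Y^{-1}(\Omb)\subset\cC_\rho\cup\Big\{\sum_i\psi_i=1\Big\}.
\end{equation}

By \eqref{obs}, $Y^*y_1-y_0=\nabla q^v$ in $\cC_\rho$. We normalize $q^v$ to have zero mean in
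each component of $\cC_\rho$, and we extend it to $\R^N$ by a fixed extension operator. Then
\[
w^v:=Y^*Ey_1-Ey_0-\nabla q^v
\]
vanishes in $\cC_\rho$. Estimate \eqref{push}, applied backwards in time, and Poincar\'e's
inequality show that $|w^v|_s$ is bounded on $\mathcal E$. Moreover, $v\mapsto w^v$ is
continuous from $\mathcal E$ into $L^2$, because $v\mapsto Y$ is continuous with values in
$C^1$.

Let $m^v$ be defined with $m_0=\eps Ey_0$ and $m_i=\eps\psi_iw^v$, so that $D_s\le C\eps$. By
Lemma~\ref{Ltransport}, for small $\eps$ the map $v\mapsto Pm^v$ is continuous from
$\mathcal E$ into a compact subset of $\mathcal E$. Let $v$ be a fixed point and
$y:=\bar y+v$. By \eqref{weber}, $y$ is a trajectory, and by interpolation it belongs to
$C^0([0,1];C^k(\Omb))$. Clearly $y(0)=\eps y_0$. In view of \eqref{close}, we have
\[
m^v(1)=\eps\,Y_*(Ey_0+w^v)=\eps\big(y_1-\nabla(q^v\circ Y^{-1})\big)\quad\text{in }\Omb,
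\]
whence $y(1)=\eps y_1$. The trajectory $\eps^{-1}y(t/\eps)$ joins $y_0$ to $y_1$ in time
$\eps$. This proves (a).\qed

\subsection{Data that are not trivial at the wall}

For each integer $j\ge2$, let $\mathcal T_j$ be the set of the trajectories with $y(0)=y_0$,
duration $T\le j$ and $\sup_t\|y(t)\|_{C^{1,1/j}}\le j$. Any trajectory starting from $y_0$
belongs to $\mathcal T_j$ for all large $j$. Put
\[
O_j:=\{x\in\Om:\ r(x)<r_0e^{-j^2}\},\qquad O_j':=\{x\in\Om:\ r(x)<r_0e^{-2j^2}\}.
\]

\begin{lemma}\label{Lbounds}
For every closed ball $B\subset O_j'$ and every $k$, the norms $\|y(T)\|_{C^k(B)}$ are finite
and bounded uniformly for $y\in\mathcal T_j$.
\end{lemma}

\begin{proof}
We regard Cauchy's invariants as an elliptic system, as in~\cite{CKV}. Let $\alpha=1/j$. All
the constants below are uniform for $y\in\mathcal T_j$ and $t\in[0,T]$.

Since $y$ is tangent to $S$, we have $|y\cdot\nabla r|\le jr$ in $\cC_{r_0}$. So $r$ changes by
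a factor of at most $e^{j^2}$ along a particle path in $\cC_{r_0}$. The flow $Y=Y_t$ of $y$ is
thus defined in $O_j$, and $Y_T^{-1}(B)$ lies in a fixed compact subset of $O_j$. Since
$y(T)=\dot Y_T\circ Y_T^{-1}$ and $\det DY=1$, it suffices to bound $Y$ and $\dot Y$ in
$C^{k,\alpha}_{\rm loc}(O_j)$ for every $k\geq1$. For $k=1$, this follows from the definition
of $\mathcal T_j$. Assume that it holds for some $k$.

For square matrices $A$ and $M$, put
$\mathcal L(A)M:=(A^TM-M^TA,\ \operatorname{cof}A:M)$. If $F=G\circ Y$, then
\[
\mathcal L(DY)DF=\big(DY^T\,(DG-DG^T)(Y)\,DY,\ (\dv G)(Y)\big).
\]
The Schauder estimate for the div-curl system in $\R^N$, applied to $G$, gives
\begin{equation}\label{ell}
\|F\|_{C^{k,\alpha}}\le C\,\|\mathcal L(DY)DF\|_{C^{k-1,\alpha}}
\end{equation}
for all $F\in C^{k,\alpha}$ supported in a given compact subset of $O_j$. Cauchy's formula for
the vorticity and incompressibility read
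\begin{equation}\label{cauchy}
\mathcal L(DY)D\dot Y=(Dy_0-Dy_0^T,\ 0).
\end{equation}

Let $Z:=(Y(\cdot+he)-Y)/h$, where $e$ is a unit vector and $h$ is small. Both $Z$ and $\dot Z$
are bounded in $C^{k-1,\alpha}_{\rm loc}$, uniformly in $h$. Take difference quotients in
\eqref{cauchy}, and recall that $\mathcal L(A)$ is a polynomial in $A$. We find that
$\mathcal L(DY)D\dot Z$ is an affine function of $DZ$, with coefficients bounded in
$C^{k-1,\alpha}_{\rm loc}$. For $\zeta\in C_c^\infty(O_j)$, estimate \eqref{ell} with
$F=\zeta\dot Z$ yields
\[
\|\zeta\dot Z\|_{C^{k,\alpha}}\le C\big(1+\|\zeta Z\|_{C^{k,\alpha}}\big).
\]
Since $Z=e$ at $t=0$, Gronwall's lemma bounds $\zeta Z$ and $\zeta\dot Z$ in $C^{k,\alpha}$,
uniformly in $h$. Letting $h\to0$, we get the claim for $k+1$.
\end{proof}

Assume now that $y_0$ is not trivial at the wall. Let $z\in K(y_0)$ and $\omega:=\curl z$.
Then $z$ is not trivial at the wall either. So there are pairwise disjoint closed balls
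$B_j\subset O_j'$, $j\ge2$, whose centers $x_j$ satisfy $\nabla\omega(x_j)\ne0$ if $N=2$ and
$\omega(x_j)\ne0$ if $N=3$. By Lemma~\ref{Lbounds}, there are numbers $M_j$ such that
\begin{equation}\label{Mj}
\|\curl y(T)\|_{C^{j+2}(B_j)}\le M_j\qquad\text{for all }y\in\mathcal T_j .
\end{equation}

We claim that there is a smooth divergence-free field $V_j$, supported in the interior of
$B_j$, with
\begin{equation}\label{Vj}
\|V_j\|_{C^j}\le2^{-j},\qquad \|\curl\,(e^{V_j})_*z\|_{C^{j+2}(B_j)}>M_j .
\end{equation}
Take $x_j$ as the origin. Choose orthogonal unit vectors $e$ and $\xi$ such that
$e\cdot\nabla\omega(0)\ne0$ if $N=2$, and $\xi\cdot\omega(0)\ne0$ if $N=3$. Let $\zeta$ be a
cutoff function supported in the interior of $B_j$ and equal to $1$ near $0$. For large
$\lambda$, put
\[
\delta:=\lambda^{-j-1},\qquad F:=-\delta\lambda^{-1}\zeta\cos(\lambda\xi\cdot x),\qquad
V_j:=(\xi\cdot\nabla F)\,e-(e\cdot\nabla F)\,\xi .
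\]
This field is divergence-free and $\|V_j\|_{C^j}=O(1/\lambda)$. In a fixed neighborhood of $0$,
we have $e^{V_j}(x)=x+\delta\sin(\lambda\xi\cdot x)\,e$. Let
$\omega_\lambda:=\curl\,(e^{V_j})_*z$, and let $l=0,\dots,j+2$.
\begin{itemize}
\item If $N=2$, the vorticity is transported as a scalar. At the point
$(l+\frac12)\pi\xi/\lambda$, we get
$\omega_\lambda-\omega=-(-1)^l\delta\,(e\cdot\nabla\omega(0)+o(1))$.
\item If $N=3$, it is transported as a vector field. At the point $l\pi\xi/\lambda$, we get
$e\cdot(\omega_\lambda-\omega)=(-1)^l\delta\lambda\,(\xi\cdot\omega(0)+o(1))$.
\end{itemize}
In both cases, a finite difference of $\omega_\lambda-\omega$ of order $j+2$ and step
$\pi/\lambda$ has modulus at least $c\delta$, with $c>0$ independent of $\lambda$. Therefore
$\|\omega_\lambda-\omega\|_{C^{j+2}(B_j)}\ge c'\delta\lambda^{j+2}=c'\lambda$, and \eqref{Vj}
holds for large $\lambda$.

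Finally, for $J\geq2$, put
\[
V:=\sum_{j\ge J}V_j,\qquad y_1:=P\big((e^V)_*z\big)+Qz .
\]
The field $V$ is smooth, divergence-free, supported in $\Omb$ and zero on $\Gamma$. Hence
$y_1\in K(y_0)$. As $J\to\infty$, we have $V\to0$ and $y_1\to z$ in $C^\infty$. In $B_j$, with
$j\ge J$, we have $\curl y_1=\curl\,(e^{V_j})_*z$. A trajectory from $y_0$ to $y_1$ would belong
to $\mathcal T_j$ for some $j\ge J$, and then \eqref{Mj} would contradict \eqref{Vj}. Since
$z\in K(y_0)$ was arbitrary, (b) is proved.\qed

\end{document}
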